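\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Situation}[Theorem]{Situation}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\colim}{colim}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Witt}{\mathrm{Witt}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
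\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\lau}{(\!(t)\!)}

\title{Relative Satake categories in equal and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a smooth affine spherical variety with connected generic Borel stabilizer. For almost all $p$, we show that the categories of equivariant constructible sheaves on the loop spaces of $X$ over $\bC\lau$, over $\overline{\mathbb F}_p\lau$ and over any $p$-adic field are equivalent, compatibly with Hecke operators. Hence the local unramified conjecture of Ben-Zvi--Sakellaridis--Venkatesh for $X$ holds over these $p$-adic fields if and only if it holds over $\bC\lau$. We deduce the $p$-adic relative Satake equivalences for the Rankin--Selberg and Gross--Prasad periods. The group case is due to Bando. The proof combines Bando's family with Wakimoto sheaves and the Drinfeld--Gaitsgory interpolation.
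\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth affine spherical variety under a reductive group $G$. The local unramified conjecture of Ben-Zvi, Sakellaridis and Venkatesh \cite[Section 7]{BZSV} describes the $L^+G$-equivariant sheaves on the loop space $LX$ by means of a graded Hamiltonian variety $\check M$ for the dual group $\check G$. In its constructible form, it predicts an equivalence with the (sheared) category of perfect complexes on $\check M/\check G$. This equivalence should respect Hecke operators and send the constant sheaf on the arc space to the structure sheaf. For $X=G$ it is the derived Satake equivalence of \cite{BF}. Over $\bC\lau$, such equivalences are also known for the Rankin--Selberg and Gross--Prasad periods \cite{BFGT,BFT} and for the symplectic and linear periods \cite{CMNO,CDMN}.

The conjecture is stated for fields of Laurent series, but the local factors of periods over number fields live on $p$-adic fields. With the Witt vector loop spaces of \cite{Zhu,BS} one can ask the same question there. Tools such as loop rotation and Beilinson--Drinfeld fusion are not available on these spaces. Bando \cite{Bando} settled the case $X=G$ by deforming the Witt vector affine Grassmannian to the usual one. We know of no earlier result for any of the periods just listed.

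In this paper we compare the two theories for all $X$ to which the conjecture applies without a Whittaker twist. Bando's proof uses universal local acyclicity on Schubert varieties. For general $X$, the bounded pieces of $LX$ are of infinite type and can contain infinitely many orbits, so we argue differently.

Assume that $G$ is split over a number field $E\subset\bC$ and that $X$ is defined over $E$. Fix a prime $\ell$ and models over $\fo=\cO_E[1/N]$, where $\ell\mid N$. Let $F$ be a finite extension of $\mathbb Q_p$ with $p\nmid N$. Let $\breve F$ be its completed maximal unramified extension, with residue field $k$, and choose an embedding $E\to\breve F$. The three fields $\bC\lau$, $k\lau$ and $\breve F$ give three categories
\[
D^{\bC}(X),\qquad D^{\eq}(X),\qquad D^{\Witt}(X)
\]
of $L^+G$-equivariant constructible $\overline{\mathbb Q}_\ell$-complexes on $LX$ with bounded support; see \S\ref{ss:sheaves}. Each of them is a module over the corresponding spherical Hecke category $\cH^{\bC}$, $\cH^{\eq}$ or $\cH^{\Witt}$. Each contains a \emph{basic object} $\delta$, the constant sheaf on $L^+X$.

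\begin{Theorem}\label{thm:intro}
Assume that the stabilizers of a Borel subgroup on its open orbit in $X$ are connected. After enlarging $N$ in a way that depends only on $X$ and $\ell$, there are, for every $F$ as above, equivalences of stable $\infty$-categories
\[
D^{\bC}(X)\simeq D^{\eq}(X)\simeq D^{\Witt}(X).
\]
They preserve the basic object and the standard t-structure. On homotopy categories they respect the Hecke actions, via monoidal equivalences $\cH^{\bC}\simeq\cH^{\eq}\simeq\cH^{\Witt}$.
\end{Theorem}

There is no condition on the ramification of $F$. The theorem does not assume the conjecture, and it has the following consequence for it.

\begin{Corollary}[Relative Satake equivalence over $p$-adic fields]\label{cor:intro}
For $X$ and $F$ as in Theorem \ref{thm:intro}, the conjecture in the form recalled above holds over $\breve F$ if and only if it holds over $\bC\lau$. Moreover, in each of the following cases and for almost all $p$, there is an equivalence of triangulated categories
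\[
D^{\Witt}(X)\simeq D^{\check G}_{\mathrm{perf}}\bigl(\Sym(\check M[-1])\bigr).
\]
\begin{enumerate}
\item[(a)] $G=\GL_n\times\GL_n$, $X=\GL_n\times\bA^n$ and $\check M=T^*\Hom(\mathrm{std}_n,\mathrm{std}_n)$.
\item[(b)] $G=\GL_{n-1}\times\GL_n$, $X=\GL_n$ and $\check M=T^*\Hom(\mathrm{std}_{n-1},\mathrm{std}_n)$.
\item[(c)] $G=\SO_{n-1}\times\SO_n$ with $n\geq3$, $X=\SO_n$, and $\check M$ is the tensor product of the standard representations of the two factors of $\check G$.
\end{enumerate}
\end{Corollary}

Here $\Sym(\check M[-1])$ is the polynomial algebra on $\check M$, with generators in degree one and zero differential.

\begin{Remark}
We comment on the scope of the result. The connectedness assumption is the condition under which $T^*X$ is hyperspherical \cite[Section 3.7]{BZSV}. We do not treat Whittaker inductions, since our argument needs $X$ to be affine. We do not discuss the compatibilities with Frobenius and factorization that are also predicted in \cite{BZSV}. The finitely many excluded primes come from spreading out, and we do not make them explicit.
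\end{Remark}

\begin{Remark}
In the Whittaker case, Iyengar--Lin--Zou \cite{ILZ} proved the geometric Casselman--Shalika formula in mixed characteristic. A different categorical form of relative Langlands duality for $p$-adic fields, on the Fargues--Fontaine curve, is studied by Takaya--Lin \cite{TL}.
\end{Remark}

\subsection{Method of proof}
We use two families of loop spaces over a base $S$. Bando's family joins $\breve F$ to $k\lau$, and power series over $\cO_{\breve F}$ join $k\lau$ to $\bC\lau$. In both, the Cartan decomposition gives sections $x_\lambda=x_0t^\lambda$ of $LX\to S$. We consider the category $\cL_S$ of equivariant complexes whose pullbacks along all $x_\lambda$ are constant, and prove that it is equivalent to the category attached to each geometric fiber.

The proof has two steps. First, we construct objects $Q_\lambda\in\cL_S$ that represent the dual of the stalk at $x_\lambda$ (Proposition \ref{prop:Q}). Wakimoto sheaves, as in \cite{AB}, reduce this to a statement about stalks at $x_0$. On the level of functions, this reduction is familiar from the Casselman--Shalika method; see \cite{Sak13}. The stalks at $x_0$ are controlled by the intersections $L^+X\cap L^+X\cdot t^{-\mu}$. These are arc spaces of the interpolation families of Drinfeld--Gaitsgory \cite{DG}. Up to affine spaces, only finitely many varieties occur among them, and none depends on the local field (Lemma \ref{lem:interpolation}). This is why a single $N$ works for all objects.

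Second, we resolve an arbitrary complex by the $Q_\lambda$, in the manner of a Godement resolution (Proposition \ref{prop:approx}). A compactness argument shows that finitely many $\lambda$ suffice in each degree. These resolutions give both full faithfulness and essential surjectivity (Theorem \ref{thm:main}).

\subsection*{Notation}
\begin{itemize}
\item $\cO=\cO_{\breve F}$, and $\varpi$ is a uniformizer of $F$. For a perfect $k$-algebra $R$ we put $W_\cO(R)=W(R)\otimes_{W(k)}\cO$.
\item $T\subset B\subset G$ are a split maximal torus and a Borel subgroup. The group $G$ acts on $X$ from the right, and $X^\bullet$ is its open orbit. We write $t^\lambda=\lambda(t)$. A cocharacter $\nu$ is antidominant if $\langle\alpha,\nu\rangle\leq0$ for all roots $\alpha$ of $B$.
\item $\Lambda=\overline{\mathbb Q}_\ell$. All functors, including $\Hom$, are derived, and Tate twists are trivialized. For a scheme $Z$ over $S$, we write $R\Gamma_c(Z,-)$ for the $!$-pushforward to $S$.
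\end{itemize}

\section{Recollections on loop spaces and spherical varieties}

\subsection{Two families of loop spaces}
\begin{Situation}\label{sit:base}
Let $S$ be an $\cO$-scheme, with a functor $R\mapsto\cA(R)$ on affine $S$-schemes, of one of the following types.
\begin{enumerate}
\item[(I)] $S=\Spec k[\epsilon]^{\mathrm{perf}}$ and $\cA(R)=W_\cO(R)[\![t]\!]/(\varpi+[\epsilon]t)$ for perfect $R$. Here $[\,\cdot\,]$ is the Teichm\"uller lift.
\item[(II)] $S=\Spec\cO$ and $\cA(R)=R[\![t]\!]$. Here we put $[r]=r$.
\item[(III)] $S$ is a geometric point of a base of type (I) or (II), with the induced functor.
\end{enumerate}
In case (I) and at its points, all schemes are replaced by their perfections. The words finitely presented, smooth and proper are then understood accordingly.
\end{Situation}

Case (I) is a line in the family of \cite[Section 2.2]{Bando}. In every case, $\cA(R)$ is a $t$-adically complete $\cO$-algebra without $t$-torsion, and $\cA(R)/t=R$ \cite[Remark 2.3, Lemmas 2.4 and 2.5]{Bando}. Thus each element is uniquely a sum $\sum_{j\geq0}[r_j]t^j$. We call the $r_j$ its \emph{digits}. In case (I), $\cA(R)=R[\![t]\!]$ at $\epsilon=0$ and $\cA(R)=W_\cO(R)$ at $\epsilon=1$.

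For an affine $\cO$-scheme $Z$ of finite type, put
\[
LZ(R)=Z(\cA(R)[1/t]),\qquad L^+Z(R)=Z(\cA(R)),\qquad L_mZ(R)=Z(\cA(R)/t^m).
\]
We write $\ev$ for the maps to $L_1Z=Z_S$. If $(f_1,\dots,f_d)\colon Z\to\bA^d$ is \'etale, then
\begin{equation}\label{eq:digits}
L^+Z\simeq Z_S\times\bA^\infty,
\end{equation}
where the coordinates on $\bA^\infty$ are the digits $f_{i,j}$ of the $f_i$ with $j\geq1$. The same holds for $L_mZ$ with $1\leq j<m$.

Let $K=L^+G$ and let $I=\ev^{-1}(B)\subset K$. Fix an equivariant closed immersion of $X$ into a representation $\bA^n$ of $G$ whose coordinates are $T$-eigenfunctions. Then $LX$ is the union of the $K$-stable affine schemes $Y_b=LX\cap t^{-b}L^+\bA^n$, along finitely presented closed immersions, and $Y_0=L^+X$.

\subsection{Sheaves and convolution}\label{ss:sheaves}
For a finitely presented $S$-scheme $Y$, let $D(Y)$ be the $\infty$-category of bounded constructible $\Lambda$-complexes. If $Y=\lim Y_i$ is a cofiltered limit of such schemes along affine maps, let $D(Y)=\colim D(Y_i)$ along pullbacks. These categories are invariant under perfection. They satisfy \'etale descent: the complexes with cohomology in a fixed range form a truncated $\infty$-category, so the colimit commutes with totalizations. For $P\in\{I,K\}$ we define
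\[
D(Y_b/P)=\mathrm{Tot}\,D(Y_b\times P^\bullet),\qquad D(LX/P)=\colim_b D(Y_b/P).
\]
Pullback is exact for the standard t-structures. The functor $f_!$ is defined for representable, separated, finitely presented $f$, and it satisfies base change and the projection formula. The three categories in the introduction are $D(LX/K)$ for suitable $S$ of type (III).

A complex on $S$ is called \emph{constant} if it is the pullback of a perfect complex of $\Lambda$-vector spaces. Since $R\Gamma(S,\Lambda)=\Lambda$, this pullback is fully faithful. Hence constant complexes are stable under cones, direct summands and truncations.

The quotients $LG/K$ and $LG/I$ are ind-proper over $S$, and they have the usual decompositions into Schubert cells. In case (I) this is \cite[Section 2 and Theorem 3.26]{Bando}. We also need the minimal parahorics $P_s\supset I$ over $S$. They are the arc groups of the group schemes over $\cO[t]$ of Pappas--Zhu \cite{PZ}, and their flag varieties in Bando's family are treated in \cite[Section 2]{BC}.

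Let $P,P'\in\{I,K\}$. For a complex $A$ on $P\backslash LG/P'$ with bounded support and $\cF\in D(LX/P')$, put
\[
A*\cF=\mathrm{pr}_*(A\otimes\mathrm{act}^*\cF)\in D(LX/P).
\]
Here $\mathrm{act}\colon LX\times LG/P'\to LX/P'$ is the action and $\mathrm{pr}$ is the first projection. By proper base change, this operation is associative and commutes with base change in $S$. Let $\pi\colon LX/I\to LX/K$ be the projection, which is proper.

Let $w$ be an element of length $l$ of the extended affine Weyl group. A reduced expression gives a representative $\dot w=t^\mu v$ with $v\in N_G(T)(\mathbb Z)$. It also gives a parametrization $c\mapsto u_w(c)\dot wI$ of the cell $IwI/I$ by $\bA^l_S$, where
\begin{equation}\label{eq:cell}
u_w(c)=\prod_{j=1}^{l}u_{\alpha_j}(\pm[c_j]t^{n_j})\in I
\end{equation}
and the $\alpha_j+n_j$ are distinct positive affine roots. Let $\Delta_w$ be the extension by zero of $\Lambda[2l]$ from this cell. Let $\cH_S^I$ be the stable subcategory of $D(I\backslash LG/I)$ generated by the $\Delta_w$.

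\begin{Lemma}\label{lem:hecke}
The category $\cH^I_S$ is closed under convolution, and each $\Delta_w$ has an inverse in it.
\end{Lemma}
\begin{proof}
When lengths add, multiplication identifies the twisted product of two cells with a cell, so $\Delta_w*\Delta_{w'}\simeq\Delta_{ww'}$. Let $s$ be a simple reflection. Convolutions of $\Delta_s$ and of the $*$-extension $\nabla_s$ of $\Lambda$ from the same cell are computed on $P_s/I=\mathbb P^1_S$. This is the flag variety of a split reductive group over $S$. As over a field, $\Delta_s*\Delta_s$ and $\nabla_s$ lie in the stable category generated by $\Delta_1$ and $\Delta_s$, and $\nabla_s$ is inverse to $\Delta_s$. Induction on the length gives both claims.
\end{proof}

Let $\cH_S$ be the category of complexes on $K\backslash LG/K$ with bounded support whose pullbacks along all sections $t^\mu$ are constant. For $A\in\cH_S$, let $\widetilde A$ be its pullback to $I\backslash LG/I$. The cohomology sheaves of $\widetilde A$ are constant on each cell, and their equivariant structures are trivial because $I$ is connected. Hence $\widetilde A\in\cH_S^I$. The projection formula gives
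\begin{equation}\label{eq:KtoI}
\pi^*(A*\pi_*\cF)\simeq\widetilde A*\cF\qquad\text{for }\cF\in D(LX/I).
\end{equation}

\subsection{The Cartan decomposition}
We recall the local structure theorem \cite{BLV}, \cite[Section 29]{Tim}. We may enlarge $E$, because an embedding into $\breve F$ extends to any finite extension that is unramified at $p$. Choose a complete toroidal embedding $\overline X$ of $X^\bullet$; it is a normal variety. The theorem provides a $B$-stable open subset $\overline X{}^\circ$ that meets every $G$-orbit, a unipotent subgroup $U\subset B$, and a $T$-stable closed subvariety $\overline T_X\subset\overline X{}^\circ$, such that the action gives an isomorphism
\[
\overline T_X\times U\simeq\overline X{}^\circ.
\]
Here $\overline T_X$ is a toric variety for a quotient $T_X$ of $T$. If $x_0$ is a point of its open orbit, then $\overline X{}^\circ\cap X^\bullet=x_0T_XU$ is the open $B$-orbit. The stabilizer of $x_0$ in $B$ is the semidirect product of $\ker(T\to T_X)$ with a unipotent group. Our connectedness assumption therefore says that this kernel is a torus. We choose a splitting $\sigma\colon T_X\to T$.

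\begin{Lemma}\label{lem:beta}
Let $\Omega=\{(x,g)\in\overline X{}^\circ\times G: xg\in\overline X{}^\circ\}$. There is a morphism $\beta\colon\Omega\to B$ with $xg=x\beta(x,g)$.
\end{Lemma}
\begin{proof}
On a dense open subset we can write $x=x_0\tau u$ and $xg=x_0\tau'u'$ with $\tau,\tau'\in T_X$ and $u,u'\in U$. Put $\beta=u^{-1}\sigma(\tau^{-1}\tau')u'$. The maps $u$ and $u'$ are regular on $\Omega$. A character $\chi$ of $T_X$ defines a rational function $f_\chi$ on $\overline X{}^\circ$. Its divisor lies outside $X^\bullet$, so it is the restriction of a $G$-stable divisor. Therefore $\chi(\tau^{-1}\tau')=f_\chi(xg)/f_\chi(x)$ has trivial divisor on the normal variety $\Omega$, and it is a unit. So $\beta$ extends to $\Omega$.
\end{proof}

\begin{Situation}\label{sit:model}
We enlarge $N$ so that the following hold over $\fo$.
\begin{itemize}
\item $X$ is smooth and affine, $X^\bullet$ is dense in every fiber, and the orbit map $G\to X$ of $x_0$ is smooth.
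\item The data above, including $\beta$, extend with the stated properties. In particular, $\overline X$ is proper, $\overline X{}^\circ\times G\to\overline X$ is surjective, and $\overline T_X$ is a split toric scheme.
\item For the orbit map $a\colon B\to X$ of $x_0$, the complex $a_*\Lambda$ is constructible and its formation commutes with every base change. This holds for suitable $N$ by \cite[Th\'eor\`eme 1.9]{Del}.
\end{itemize}
We will enlarge $N$ once more, in the proof of Proposition \ref{prop:constant}.
\end{Situation}

For $\lambda\in X_*(T)$, put $x_\lambda=x_0t^\lambda\in LX(S)$. Let $\cV\subset X_*(T)$ be the preimage of the support of the fan of $\overline T_X$. It contains $0$. Part (b) of the next lemma is the Cartan decomposition of Luna--Vust \cite{LV} and Sakellaridis \cite{Sak12}. We include the proof because we need it for all fibers of our families.

\begin{Lemma}\label{lem:cartan}
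Let $\Spec\kappa\to S$ be a geometric point and let $L=\cA(\kappa)[1/t]$.
\begin{enumerate}
\item[(a)] For $\lambda\in\cV$, any $R$ and any $g\in I(R)$, there is $g'\in L^+B(R)$ with $x_\lambda g=x_\lambda g'$.
\item[(b)] $X^\bullet(L)=\bigcup_{\lambda\in\cV}x_\lambda K(\kappa)$.
\item[(c)] Let $y\in Y_b(\kappa)$ and $m\geq1$. There is a map $\gamma\colon\bA^1_\kappa\to Y_b$ with $\gamma(0)=y$ and $\gamma\equiv y$ modulo $t^m$, whose geometric generic point lies in the $K$-orbit of $x_\lambda$ for some $\lambda\in\cV$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) The point $x_\lambda$ extends to a point of $\overline X{}^\circ(\cA(R))$. Modulo $t$, the point $x_\lambda g$ lies in $\overline X{}^\circ$, since this subset is $B$-stable. As $t$ lies in the Jacobson radical, $(x_\lambda,g)\in\Omega(\cA(R))$. Take $g'=\beta(x_\lambda,g)$.

(b) The ring $\cA(\kappa)$ is a complete discrete valuation ring, so a point of $X^\bullet(L)$ extends to $\overline X(\cA(\kappa))$. An element of $K(\kappa)$ moves it into $\overline X{}^\circ(\cA(\kappa))$, and an element of $U(\cA(\kappa))$ then moves it into $\overline T_X(\cA(\kappa))\cap T_X(L)$. Such a point has the form $x_\lambda\tau$ with $\lambda\in\cV$ and $\tau\in T(\cA(\kappa))$.

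(c) Choose a function $h$ on $X_L$ that vanishes outside $X^\bullet$ and is nonzero in the local ring at $y$. Since $X_L$ is smooth, a neighborhood of $y$ has a parametrization by convergent power series. Restricting it to a general line gives a curve $\phi(z)=y+\sum_{i\geq1}y_iz^i$ in $X$ with $h(\phi(z))\neq0$. After replacing $z$ by $t^ez$ for large $e$, we have $y_i\in t^{mi}\cA(\kappa)^n$ and
\[
h(\phi(z))=h_0z^r\Bigl(1+\sum_{i\geq1}h_iz^i\Bigr)\quad\text{with }h_0\neq0\text{ and }h_i\in t^i\cA(\kappa)\text{ for }i\geq1.
\]
Put $\gamma(c)=\phi([c])$. For $c\neq0$ this loop lies in $X^\bullet$. Now apply (b) to the geometric generic point of $\bA^1_\kappa$.
\end{proof}

\section{Sheaves with constant stalks}
We work in Situations \ref{sit:base} and \ref{sit:model}.

\begin{Definition}
Let $\cL_S\subset D(LX/K)$ be the full subcategory of those $\cF$ for which $x_\lambda^*\cF$ is constant for all $\lambda\in\cV$.
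\end{Definition}

This subcategory is stable under cones and truncations. If $S$ is a geometric point, it is the whole category.

\subsection{The stalk at the base point}
For a $B$-equivariant complex $M$ on $X$, let $M^+\in D(LX/I)$ be the extension by zero of $\ev^*M$ from $L^+X$. For example, $\Lambda^+=\pi^*\delta$.

\begin{Proposition}\label{prop:constant}
After enlarging $N$, the complex $x_0^*(A*M^+)$ is constant for all $A\in\cH^I_S$ and $M\in\{\Lambda,a_*\Lambda\}$.
\end{Proposition}

The proof needs the following construction. Fix $\mu\in X_*(T)$, and grade $\fo[X]$ so that $f(xt^\mu)=t^{\deg f}f(x)$ for homogeneous $f$. Let $\widetilde X_\mu$ be the $\fo$-scheme whose $R$-points are the graded homomorphisms
\[
\fo[X]\longrightarrow R[z,z']/(zz'),\qquad\deg z=1,\quad\deg z'=-1.
\]
It is the special fiber of the interpolation family of \cite{DG}. Setting $(z,z')=(1,0)$ and $(0,1)$ gives two maps $q_0,q_1\colon\widetilde X_\mu\to X$. Explicitly, $\widetilde X_\mu=X^+\times_{X^0}X^-$, where $X^+$, $X^-$ and $X^0$ are cut out in $X$ by the coordinates of negative, positive and nonzero degree, respectively. So the triple $(\widetilde X_\mu,q_0,q_1)$ depends only on the signs of the degrees of the coordinates. In particular, \emph{only finitely many such triples occur}.

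\begin{Lemma}\label{lem:interpolation}
Let $m$ be larger than the absolute values of the degrees of the coordinates. Then
\[
C_\mu=\{x\in L^+X: xt^\mu\in L^+X\}
\]
is the preimage of a closed subscheme $C_{\mu,m}\subset L_mX$. There is a map $\rho\colon C_{\mu,m}\to\widetilde X_{\mu,S}$ with $q_0\rho(x)=\ev(x)$ and $q_1\rho(x)=\ev(xt^\mu)$. On each connected component of $\widetilde X_{\mu,S}$, the complex $\rho_!\Lambda$ is a shift of $\Lambda$.
\end{Lemma}

\begin{proof}[Proof of Proposition \ref{prop:constant}]
It suffices to treat $A=\Delta_w$. Write $\dot w=t^\mu v$ and choose $m$ as in Lemma \ref{lem:interpolation}. Let $M_w$ be the pullback of $M$ to $\widetilde X_\mu$ along $y\mapsto q_1(y)v$. Let $\cE$ be the extension by zero of $\rho^*M_w$ to $L_mX$. By \eqref{eq:cell} and base change, the restriction of $\Delta_w*M^+$ to $L^+X$ is the pullback of
\[
\cE'=\mathrm{pr}_!\,\theta^*\cE[2l],\qquad\text{where }\theta\colon L_mX\times\bA^l\to L_mX,\quad(x,c)\mapsto xu_w(c).
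\]

Let $V\subset L_mX$ be the fiber of $\ev$ over $x_0$. By \eqref{eq:digits}, it is an affine space over $S$. Since the orbit map $G\to X$ is smooth, there is a map $g\colon V\to\ker(K\to G_S)$ with $x_0g(x)\equiv x$ modulo $t^m$. As $\Delta_w*M^+$ is $I$-equivariant, $\cE'|_V$ is the pullback of $x_0^*(\Delta_w*M^+)$ from $S$. Hence $x_0^*(\Delta_w*M^+)$ is a shift of
\begin{equation}\label{eq:integral}
R\Gamma_c(V\times\bA^l,\theta^*\cE).
\end{equation}

Let $\bar u_w\colon\bA^l\to B$ be the reduction of $u_w$ modulo $t$. It is the product of the $u_{\alpha_j}(\pm c_j)$ with $n_j=0$, and it is defined over $\fo$. We map $\bA^l$ to $X$ by $c\mapsto x_0\bar u_w(c)$. The substitution $(x,c)\mapsto(xu_w(c),c)$ identifies $V\times\bA^l$ with $L_mX\times_{X_S}\bA^l_S$. So \eqref{eq:integral} equals $R\Gamma_c(C_{\mu,m}\times_{X_S}\bA^l_S,\rho^*M_w)$. By Lemma \ref{lem:interpolation} and the projection formula, this is a finite sum of shifts of direct summands of
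\begin{equation}\label{eq:finite}
R\Gamma_c(Z_{w,S},M_w),\qquad\text{where }Z_w=\widetilde X_\mu\times_{q_0,X}\bA^l.
\end{equation}

The pair $(Z_w,M_w)$ is defined over $\fo$. The coordinates $c_j$ with $n_j>0$ split off as a factor that is an affine space. After removing this factor, the pair depends only on $(\widetilde X_\mu,q_0,q_1)$, on the element $v$ of the finite group $N_G(T)(\mathbb Z)$, and on a signed sequence of distinct positive roots. So, up to shift, the complexes \eqref{eq:finite} are pullbacks of finitely many constructible complexes on $\Spec\fo$. These do not depend on $p$ or $F$. We enlarge $N$ so that they are all lisse. They then become constant over the strictly henselian ring $\cO$, and hence over $S$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:interpolation}]
An arc $x$ lies in $C_\mu$ if and only if $t^{-\deg f}$ divides $f(x)$ for each coordinate $f$ of negative degree. This defines $C_{\mu,m}$. To such an $x$ we attach the homomorphism $f\mapsto f(x)z^{\deg f}$. This identifies $C_\mu(R)$ with the set of graded homomorphisms
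\[
\fo[X]\longrightarrow\cA(R)[z,z']/(zz'-t)\subset\cA(R)[z^{\pm1}].
\]
We recover $x$ at $z=1$ and $xt^\mu$ at $z'=1$. Reduction modulo $t$ gives a map $C_\mu\to\widetilde X_{\mu,S}$. By the choice of $m$, it factors through a map $\rho$ on $C_{\mu,m}$, which has the stated compositions with $q_0$ and $q_1$.

At a point of $X^0$, choose coordinates $f_1,\dots,f_d$ whose differentials form a basis of $\Omega_{X/\fo}$. The locus where $(f_i)\colon X\to\bA^d$ is not \'etale is defined by a homogeneous ideal. Some homogeneous element $h$ of this ideal does not vanish at the chosen point, and it must have degree zero. Let $X'=\{h\neq0\}$. The open subschemes $\widetilde X'_\mu$ obtained in this way cover $\widetilde X_\mu$.

A lift along the \'etale map $X'\to\bA^d$ over a graded nilpotent thickening is unique, and hence graded. This has two consequences. First, $\widetilde X'_\mu$ is \'etale over the corresponding scheme for $\bA^d$, which is again $\bA^d$. Thus $\widetilde X_\mu$ is smooth. Second, by lifting modulo all powers of $t$ and passing to the limit in each degree, we get
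\[
C_\mu\cap L^+X'\simeq\widetilde X'_{\mu,S}\times\bA^\infty.
\]
The coordinates on $\bA^\infty$ are the digits $f_{i,j}$ with $j>\max(0,-\deg f_i)$. By \eqref{eq:digits}, we obtain $C_{\mu,m}\cap L_mX'$ by setting the digits with $j\geq m$ equal to zero. So $\rho$ is a Zariski locally trivial bundle of affine spaces, and $\rho_!\Lambda$ is Zariski locally a shift of $\Lambda$. The connected components of $\widetilde X_{\mu,S}$ are normal, so a local system that is trivial on a dense open subset of one of them is trivial. This proves the last claim.
\end{proof}

\subsection{Representing the stalk functors}
\begin{Lemma}\label{lem:wakimoto}
For each $\lambda\in\cV$, there are an object $J_\lambda$ that is invertible in $\cH^I_S$ and an isomorphism
\[
x_\lambda^*\cF\simeq x_0^*(J_\lambda*\cF),
\]
natural in $\cF\in D(LX/I)$ and compatible with base change in $S$.
\end{Lemma}
\begin{proof}
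Let $\nu$ be antidominant and let $w=t^\nu$. Apply Lemma \ref{lem:cartan}(a) to $u_w\in I(\bA^l_S)$. It gives $g'\in L^+B(\bA^l_S)$ with
\[
x_\lambda u_wt^\nu=x_\lambda g't^\nu=x_{\lambda+\nu}\cdot(t^{-\nu}g't^\nu).
\]
The last factor lies in $L^+B\subset I$ because $\nu$ is antidominant. So the pullback of $\cF$ along $x_\lambda u_wt^\nu\colon\bA^l_S\to LX/I$ is the pullback of $x_{\lambda+\nu}^*\cF$ from $S$. Applying $R\Gamma_c(\bA^l_S,-)[2l]$ gives
\[
x_\lambda^*(\Delta_{t^\nu}*\cF)\simeq x_{\lambda+\nu}^*\cF.
\]
Choose $\nu$ so that $\lambda+\nu$ is antidominant as well. The same formula, for $0\in\cV$, gives $x_0^*(\Delta_{t^{\lambda+\nu}}*\cF)\simeq x_{\lambda+\nu}^*\cF$. By Lemma \ref{lem:hecke}, we may take $J_\lambda=\Delta_{t^{\lambda+\nu}}*\Delta_{t^\nu}^{-1}$.
\end{proof}

Together with Proposition \ref{prop:constant} for $M=\Lambda$, this shows that $\delta\in\cL_S$.

\begin{Proposition}\label{prop:Q}
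For each $\lambda\in\cV$, there are an object $Q_\lambda\in D(LX/K)$ and a map $e_\lambda\colon x_\lambda^*Q_\lambda\to\Lambda$ with the following properties.
\begin{enumerate}
\item[(a)] For all $\cF\in D(LX/K)$, the map $e_\lambda$ induces an isomorphism $\Hom(\cF,Q_\lambda)\simeq\Hom(x_\lambda^*\cF,\Lambda)$.
\item[(b)] The restriction of $(Q_\lambda,e_\lambda)$ to any geometric point of $S$ also satisfies (a).
\item[(c)] $Q_\lambda$ lies in degrees $\geq0$.
\item[(d)] $A*Q_\lambda\in\cL_S$ for all $A\in\cH_S$. In particular, $Q_\lambda\in\cL_S$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Let $Q=(a_*\Lambda)^+$. The counit of $(a^*,a_*)$ gives a map $x_0^*Q\to\Lambda$. We claim that it induces an isomorphism
\begin{equation}\label{eq:Q}
\Hom(\cF,Q)\simeq\Hom(x_0^*\cF,\Lambda)\qquad\text{for }\cF\in D(LX/I).
\end{equation}
Since $L^+X$ is closed in $LX$, we may restrict $\cF$ to $L^+X$. The map $x_0\colon S\to L^+X/I$ is the quotient by $I$ of the orbit map $I\to L^+X$. At level $m$, this orbit map is the composite
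\[
L_mG\times_{G_S}B_S\longrightarrow L_mX\times_{X_S}B_S\longrightarrow L_mX.
\]
The first arrow is a locally trivial bundle of affine spaces, because $G\to X$ is smooth. The second is the base change of $a$ along the smooth map $\ev$. So the $*$-pushforward of $\Lambda$ along the composite is $\ev^*a_*\Lambda$. By smooth base change, this stays true after taking the product with any number of copies of $L_mG\times_{G_S}B_S$. Passing to the colimit over $m$ and then to the totalization gives \eqref{eq:Q}.

Now put $Q_\lambda=\pi_*(J_\lambda^{-1}*Q)$. For $\cF\in D(LX/K)$, adjunction, \eqref{eq:Q} and Lemma \ref{lem:wakimoto} give
\[
\Hom(\cF,Q_\lambda)\simeq\Hom(J_\lambda*\pi^*\cF,Q)\simeq\Hom(x_0^*(J_\lambda*\pi^*\cF),\Lambda)\simeq\Hom(x_\lambda^*\cF,\Lambda).
\]
Let $e_\lambda$ be the image of the identity of $Q_\lambda$. This proves (a). The complex $a_*\Lambda$, the functors $\pi_*$ and $J_\lambda*-$, and the maps above all commute with base change in $S$. This gives (b). By (a), the map $\tau^{<0}Q_\lambda\to Q_\lambda$ is zero, which gives (c). Finally, let $\lambda'\in\cV$. By Lemma \ref{lem:wakimoto} and \eqref{eq:KtoI},
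\[
x_{\lambda'}^*(A*Q_\lambda)\simeq x_0^*\bigl(J_{\lambda'}*\widetilde A*J_\lambda^{-1}*Q\bigr).
\]
This is constant by Lemma \ref{lem:hecke} and Proposition \ref{prop:constant}, which proves (d).
\end{proof}

\subsection{Resolutions}
Let $\cQ_S\subset\cL_S$ be the stable subcategory generated by the $Q_\lambda$.

\begin{Proposition}\label{prop:approx}
For each $\cG\in\cL_S$ and each integer $r$, there is a fiber sequence $\cG_r\to\cG\to\cR_r$ with $\cR_r\in\cQ_S$ and with $\cG_r$ in degrees $\geq r$.
\end{Proposition}
\begin{proof}
Suppose that $\cG$ lies in degrees $\geq i$. We construct a map $\cG\to\cR$ with $\cR\in\cQ_S$ whose fiber lies in degrees $\geq i+1$. This fiber again lies in $\cL_S$, so the proposition follows by iteration and the octahedral axiom.

For $\lambda\in\cV$, regard the constant complex $x_\lambda^*\cG$ as a complex of vector spaces $V_\lambda$. It lies in degrees $\geq i$. By Proposition \ref{prop:Q}(a), the identity of $V_\lambda$ corresponds to a map
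\[
\eta_\lambda\colon\cG\to Q_\lambda\otimes V_\lambda,
\]
and $x_\lambda^*\eta_\lambda$ has a left inverse. Let $\mathcal N_\lambda\subset H^i(\cG)$ be the kernel of $H^i(\eta_\lambda)$. It is an equivariant constructible sheaf with $x_\lambda^*\mathcal N_\lambda=0$. So it vanishes on the orbit of $x_\lambda$ in every geometric fiber.

Let $\cG$ be supported on $Y_b$. The sheaf $H^i(\cG)$ is pulled back along a map from $Y_b$ to a finitely presented affine $S$-scheme. This map involves only finitely many digits, so it depends only on the coordinates modulo $t^m$ for some $m$. Let $y$ be a geometric point of $Y_b$, and choose $\gamma$ and $\lambda$ as in Lemma \ref{lem:cartan}(c). Then $\gamma^*H^i(\cG)$ is a constant sheaf on $\bA^1_\kappa$. Its subsheaf $\gamma^*\mathcal N_\lambda$ has zero generic stalk, so it is zero. In particular, $\mathcal N_\lambda$ vanishes at $y$.

Thus the constructible sets $\{y:(\mathcal N_\lambda)_y=0\}$ cover $Y_b$. An affine scheme is compact in the constructible topology, so the sets indexed by some finite $\Sigma\subset\cV$ already cover. Put $\cR=\bigoplus_{\lambda\in\Sigma}Q_\lambda\otimes V_\lambda$. By Proposition \ref{prop:Q}(c), it lies in degrees $\geq i$. The map $(\eta_\lambda)\colon\cG\to\cR$ is injective on $H^i$, so its fiber lies in degrees $\geq i+1$.
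\end{proof}

\subsection{Comparison of the fibers}
\begin{Theorem}\label{thm:main}
For every geometric point $s$ of $S$, restriction is an equivalence
\[
s^*\colon\cL_S\longrightarrow D(LX_s/K_s).
\]
Moreover, $\cH_S*\cL_S\subset\cL_S$.
\end{Theorem}
\begin{proof}
Let $\cF,\cG\in\cL_S$, and consider the map
\begin{equation}\label{eq:ff}
\Hom(\cF,\cG)\longrightarrow\Hom(s^*\cF,s^*\cG).
\end{equation}
For $\cG=Q_\lambda$, Proposition \ref{prop:Q}(a) and (b) identify it with the restriction map on $\Hom(x_\lambda^*\cF,\Lambda)$. This is an isomorphism because $x_\lambda^*\cF$ is constant. Hence \eqref{eq:ff} is an isomorphism for $\cG\in\cQ_S$. For general $\cG$, take the fiber sequence of Proposition \ref{prop:approx}. If $\cF$ lies in degrees $\leq j$, then $\Hom(\cF,\cG_r)$ and $\Hom(s^*\cF,s^*\cG_r)$ lie in degrees $\geq r-j$. As $r$ is arbitrary, \eqref{eq:ff} is an isomorphism. So $s^*$ is fully faithful.

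Its essential image is therefore closed under cones. It contains the $s^*Q_\lambda$, and so it contains $\cQ_s$. It is also closed under truncations, since $\cL_S$ is and $s^*$ is t-exact. Let $\cG$ be an object on the fiber, lying in degrees $\leq j$. Apply Proposition \ref{prop:approx} over $s$ with $r=j+2$. It gives $\cG\simeq\tau^{\leq j}\cR_r$ with $\cR_r\in\cQ_s$. So $s^*$ is essentially surjective.

Finally, let $A\in\cH_S$ lie in degrees $\geq-c$, and let $\cG\in\cL_S$. Then $A*\cG_r$ lies in degrees $\geq r-c$. For large $r$, the bounded complex $A*\cG$ is therefore a truncation of $A*\cR_r$. The latter lies in $\cL_S$ by Proposition \ref{prop:Q}(d).
\end{proof}

\section{Relative Satake equivalences over $p$-adic fields}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
We first consider the variety $G$ with the action $x\cdot(g_1,g_2)=g_1^{-1}xg_2$ of $G\times G$. We take the Borel subgroup $B^-\times B$ and the base point $x_0=1$, whose stabilizer is $T$. We enlarge $N$ so that Theorem \ref{thm:main} applies to this variety too. Its sections $x_\lambda$ have the form $t^\mu$. By Lemma \ref{lem:cartan}(b), the $\mu$ that occur meet every Weyl group orbit. So its category $\cL_S$ is $\cH_S$, and the Hecke action through the first factor is convolution. By Theorem \ref{thm:main}, $\cH_S$ is closed under convolution, and restriction to any geometric point is a monoidal equivalence. In case (I), this gives another proof of \cite[Theorem 1.1]{Bando} for our coefficients and primes.

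Now let $s,s'$ be two geometric points of $S$. By Theorem \ref{thm:main} for $X$, we obtain an equivalence
\[
s'^*\circ(s^*)^{-1}\colon D(LX_s/K_s)\longrightarrow D(LX_{s'}/K_{s'}).
\]
It preserves the basic object because $\delta\in\cL_S$. It is t-exact because both restrictions commute with truncations. It respects the Hecke actions because $\cL_S$ is a module over $\cH_S$ and convolution commutes with base change.

Take $S$ of type (I), with the points $\epsilon=0$ and $\epsilon=1$. Since our categories are invariant under perfection, we get $D^{\eq}(X)\simeq D^{\Witt}(X)$. Next take $S$ of type (II), with the closed point and the point given by an embedding $\breve F\to\bC$ that extends $E\subset\bC$. We get $D^{\eq}(X)\simeq D^{\bC}(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
We transport the derived Satake equivalence along $\cH^{\bC}\simeq\cH^{\Witt}$. The conjecture is a statement about a module category together with its basic object, so the first assertion follows from Theorem \ref{thm:intro}.

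In cases (a) and (b), the generic Borel stabilizer is the set of invertible elements in an affine subspace of a matrix algebra, so it is connected. In case (c) it is trivial \cite{KMS}. Hence Theorem \ref{thm:intro} applies. Dividing first by the arc group of the second factor of $G$, we identify $D^{\bC}(X)$ with
\[
D_{L^+\GL_n}(\mathrm{Gr}_{\GL_n}\times L\bA^n),\qquad D_{L^+\GL_{n-1}}(\mathrm{Gr}_{\GL_n}),\qquad D_{L^+\SO_{n-1}}(\mathrm{Gr}_{\SO_n}),
\]
respectively. The finite-dimensional approximations of these spaces have finitely many orbits, so all equivariant local systems on the orbits have finite monodromy. After choosing $\Lambda\simeq\bC$, we may therefore pass to the analytic topology. The first category is then the one denoted $D_{*\mathbf G_{\mathbf O}}(\mathbf{Gr}\times\mathbf V)$ in \cite{BFGT}, which is equivalent to the other two versions defined there by renormalization. The three categories are identified with $D^{\check G}_{\mathrm{perf}}(\Sym(\check M[-1]))$ in \cite[Section 1.3]{BFGT}, \cite[Sections 1.5 and 1.7]{BFGT} and \cite[Section 2.2]{BFT}, respectively.
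\end{proof}

\begin{thebibliography}{CDMN26}
\bibitem[AB09]{AB} S.~Arkhipov and R.~Bezrukavnikov, \emph{Perverse sheaves on affine flags and Langlands dual group}, Israel J. Math. 170 (2009).
\bibitem[Ban23]{Bando} K.~Bando, \emph{Derived Satake category and affine Hecke category in mixed characteristics}, arXiv:2310.16244.
\bibitem[B\c{C}26]{BC} S.~Bartling and R.~\c{C}ilo\u{g}lu, \emph{Parahoric motivic Hecke categories in equal and mixed characteristic}, arXiv:2609.05123.
\bibitem[BF08]{BF} R.~Bezrukavnikov and M.~Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008).
\bibitem[BFGT19]{BFGT} A.~Braverman, M.~Finkelberg, V.~Ginzburg and R.~Travkin, \emph{Mirabolic Satake equivalence and supergroups}, arXiv:1909.11492.
\bibitem[BFT19]{BFT} A.~Braverman, M.~Finkelberg and R.~Travkin, \emph{Orthosymplectic Satake equivalence}, arXiv:1912.01930.
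\bibitem[BLV86]{BLV} M.~Brion, D.~Luna and Th.~Vust, \emph{Espaces homog\`enes sph\'eriques}, Invent. Math. 84 (1986).
\bibitem[BS17]{BS} B.~Bhatt and P.~Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).
\bibitem[BZSV24]{BZSV} D.~Ben-Zvi, Y.~Sakellaridis and A.~Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.
\bibitem[CDMN26]{CDMN} T.-H.~Chen, S.~K.~Devalapurkar, M.~Macerato and D.~Nadler, \emph{Relative Langlands duality for linear periods}, arXiv:2610.31771.
\bibitem[CMNO22]{CMNO} T.-H.~Chen, M.~Macerato, D.~Nadler and J.~O'Brien, \emph{Quaternionic Satake equivalence}, preprint (2022).
\bibitem[Del77]{Del} P.~Deligne, \emph{Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, in SGA $4\frac12$, Lecture Notes in Math. 569, Springer, 1977.
\bibitem[DG14]{DG} V.~Drinfeld and D.~Gaitsgory, \emph{On a theorem of Braden}, Transform. Groups 19 (2014).
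\bibitem[ILZ24]{ILZ} A.~Iyengar, M.~Lin and K.~Zou, \emph{Geometric Casselman--Shalika in mixed characteristic}, preprint (2024).
\bibitem[KMS03]{KMS} S.~Kato, A.~Murase and T.~Sugano, \emph{Whittaker--Shintani functions for orthogonal groups}, Tohoku Math. J. 55 (2003).
\bibitem[LV83]{LV} D.~Luna and Th.~Vust, \emph{Plongements d'espaces homog\`enes}, Comment. Math. Helv. 58 (1983).
\bibitem[PZ13]{PZ} G.~Pappas and X.~Zhu, \emph{Local models of Shimura varieties and a conjecture of Kottwitz}, Invent. Math. 194 (2013).
\bibitem[Sak12]{Sak12} Y.~Sakellaridis, \emph{Spherical varieties and integral representations of $L$-functions}, Algebra Number Theory 6 (2012).
\bibitem[Sak13]{Sak13} Y.~Sakellaridis, \emph{Spherical functions on spherical varieties}, Amer. J. Math. 135 (2013).
\bibitem[Tim11]{Tim} D.~Timashev, \emph{Homogeneous spaces and equivariant embeddings}, Encyclopaedia Math. Sci. 138, Springer, 2011.
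\bibitem[TL26]{TL} Y.~Takaya and M.~Lin, \emph{Categorification of local relative Langlands duality}, arXiv:2601.02258.
\bibitem[Zhu17]{Zhu} X.~Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).
\end{thebibliography}
\end{document}
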